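\documentclass[12pt]{amsart}
\usepackage{amsmath, fullpage, amsthm, stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Ksep}{K^{\mathrm{sep}}}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Generalized power series and the ramification filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a complete discretely valued field of characteristic $p$ with perfect residue field. We give an explicit description of the upper ramification filtration of the absolute Galois group of $K$. Such a description was known, by work of Abrashkin, for quotients of nilpotency class less than $p$. We expand the periods of a Galois representation as generalized power series and multiply each term by the units digit of its exponent in base $p$; the coefficients of the resulting logarithmic derivative generate the ramification ideals. For the maximal pro-$p$ quotient, this yields a closed formula for generators of these ideals in the Magnus algebra, with no restriction on the class, the exponent, or $p$. We also obtain a criterion in mixed characteristic in terms of $(\varphi,\Gamma)$-modules.
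\end{abstract}

\maketitle

\section{Introduction}

The ramification of an abelian extension of a local field of characteristic $p$ can be read off from a defining equation. For instance, if $a$ is a positive integer prime to $p$, then the extension defined by $y^p-y=t^{-a}$ has its unique break at $a$. From now on, let $k$ be a perfect field of characteristic $p>0$, put $K=k((t))$, and let $G^w$ be the ramification subgroups of $G=\Gal(\Ksep/K)$ in the upper numbering.

It is a long-standing problem to describe the subgroups $G^w$ explicitly without assuming commutativity. The maximal pro-$p$ quotient $G(p)$ of $G$ is free, so its arithmetic content lies in the position of these subgroups. The main result on the problem is due to Abrashkin \cite{ab1, ab3, ab-forms}, who for finite $k$ described the filtration modulo the $p$-th term of the lower central series of $G(p)$. In that range the group corresponds to a Lie algebra through the Campbell--Hausdorff formula, and he wrote down generators of the ideals corresponding to the $G^w$. Beyond class $p-1$ this correspondence is unavailable, and the results known to us concern particular groups \cite{elder-keating, imai}.

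The first purpose of this paper is to remove the restriction on the class, and with it the restriction to $p$-groups. Let $\rho$ be a representation of $G$ in the units of a finite $\FF_p$-algebra, and let $f$ be a period of $\rho$, that is, an invertible solution of the associated Frobenius equation. Expand $f$ as a generalized power series in $t$. Let $\partial$ be the derivation $t\,d/dt$ of $\Ksep$, and let $\delta$ be the operator which multiplies $t^i$ by the units digit of the $p$-adic expansion of $i \in \QQ$. These two operators agree on $K$ but not on $\Ksep$, and we consider
\[
\Theta=(\delta(f)-\partial(f))\,f^{-1}=\sum_{\gamma \in \QQ} \Theta_\gamma t^{-\gamma}.
\]
We show that the largest break of $\rho$ is the pole order of $\Theta$, and that the ideal generated by $\rho(G^w)-1$ is the one defined by the $\Theta_\gamma$ with $\gamma\geq w$ (see Theorem~\ref{T:main}). The second purpose is to make this explicit in the universal case: we identify $\FF_p\llbracket G(p)\rrbracket$ with an algebra of noncommutative power series and give a closed formula for generators of every ramification ideal (see Theorem~\ref{T:magnus}).

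The approach comes from Kedlaya's description of the algebraic closure of $K$ \cite{k-series1, k-algebraicity}. There, the coefficients of an algebraic generalized power series are products of Frobenius-semilinear maps, selected by the base-$p$ digits of the exponent. Here, the universal period is an ordered product of Frobenius twists of just this kind, and the point is that one digit of the exponent already detects the ramification. To prove this, we substitute $t(1+z)$ for $t$ in two ways, once term by term and once by Taylor expansion. The ratio of the two results is fixed by Frobenius, which turns a radius of convergence into an exact condition on coefficients.

In \S\ref{sec:counterexample}, we show that the derivation $\partial$ alone does not suffice. In \S\ref{sec:corollaries}, we show that it does suffice in small class, where we find a formula of Abrashkin's type. Local fields of characteristic zero are treated in \S\ref{sec:mixed}. The ideas taken from earlier work are listed in \S\ref{sec:literature}.

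\section{A counterexample}
\label{sec:counterexample}

We first fix notation for representations and their periods. We then show that the most direct generalization of the Artin--Schreier formula for the break is false.

\begin{defn}
Let $H=\kbar((t^{\QQ}))$ be the field of generalized power series $x=\sum_{i\in\QQ}x_it^i$ with coefficients in $\kbar$ and well-ordered support. This field is algebraically closed, and we take $\Ksep$ to be the separable closure of $K$ in $H$. Let $v(x)$ be the least element of the support of $x$, with $v(0)=\infty$. Let $\varphi$ be the $p$-th power map, and let $\partial$ be the unique derivation of $\Ksep$ extending $t\,d/dt$. Let $\ZZ'$ be the set of positive integers prime to $p$.
\end{defn}

\begin{defn}
An \emph{algebra} is a finite associative unital $\FF_p$-algebra $A$, not necessarily commutative. Ideals are two-sided. For $R$ a commutative $\FF_p$-algebra, put $A_R=A\otimes_{\FF_p}R$, and define $I_R$ likewise for an ideal $I$. Operators on $R$, including $\varphi$, act on $A_R$ through the second factor. The \emph{entries} of an element of $A_R$ are its coordinates in $R$ with respect to a basis of $A$. The ideal \emph{defined by} a subset of $A_{\kbar}$ is the smallest ideal $I$ of $A$ such that $I_{\kbar}$ contains this subset.

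Elements of $A_H$ are generalized power series with coefficients in $A_{\kbar}$. We define $v$ on them as before, so that $v(xy)\geq v(x)+v(y)$ and $v(\varphi(x))=pv(x)$.
\end{defn}

\begin{defn}
Let $\rho: G\to A^\times$ be a continuous homomorphism. A \emph{period} of $\rho$ is a unit $f$ of $A_{\Ksep}$ such that $g(f)=\rho(g)^{-1}f$ for all $g\in G$. The \emph{break} of $\rho$ is
\[
b(\rho)=\inf\{w>0: \rho(G^w)=1\};
\]
for $w>0$, we have $\rho(G^w)=1$ if and only if $w>b(\rho)$. The \emph{ramification ideal} $I^w(\rho)$ is the ideal of $A$ generated by $\rho(g)-1$ for $g\in G^w$.
\end{defn}

\begin{remark} \label{R:periods}
Periods exist: if $\rho$ factors through $\Gal(L/K)$ with $L/K$ finite and $\theta$ generates a normal basis of $L$, we may take $f=\sum_{g\in\Gal(L/K)}\rho(g)\otimes g(\theta)$. A period is unique up to right multiplication by $A_K^\times$, and it satisfies
\begin{equation} \label{eq:frobenius}
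\varphi(f)=fe \qquad \mbox{for some } e\in A_K^\times.
\end{equation}
Conversely, let $e\in A_K^\times$ be given. By Lang's theorem, \eqref{eq:frobenius} has solutions in $A_H^\times$, and they all lie in $A_{\Ksep}$. Each solution is a period of the homomorphism $\rho(g)=f\,g(f)^{-1}$. When $A$ is a matrix algebra, $e$ is the Frobenius matrix of an \'etale $\varphi$-module.
\end{remark}

\begin{defn} \label{D:reduced}
An algebra is \emph{local} if it has the form $\FF_p\oplus J$ with $J$ a nilpotent ideal. For $A$ local, a finite sum $e=1+\sum_{a\in\ZZ'}D_at^{-a}$ with $D_a\in J_{\kbar}$ is said to be \emph{reduced}. For such $e$, the ordered product
\begin{equation} \label{eq:product}
\cdots\varphi^{-3}(e)\,\varphi^{-2}(e)\,\varphi^{-1}(e)
\end{equation}
defines an element of $A_H^\times$. Indeed, the exponents $-ap^n$ with $n<0$ and $D_a\neq0$ form a well-ordered set, and a nonzero term of the expanded product involves a bounded number of them. The product \eqref{eq:product} solves the equation $\varphi(f)=fe$.
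\end{defn}

If $e \in A_K$ is reduced and $J^2=0$, then Artin--Schreier theory says that $b(\rho)$ is the pole order of $\partial(f)f^{-1}$. We will see in Corollary~\ref{C:small class} that this persists as long as $J^{p+1}=0$. It can fail at the next step.

\begin{example} \label{exa:counter}
Take $p=3$ and $A=\FF_3[X,Y]/(X^3,Y^3)$, so that $J^4\neq0$ and $J^5=0$. Write $E(W)=1+W+W^2/2$, and put
\[
Z=XYt^{-15},\qquad e=E(Xt^{-7})\,E(Yt^{-8})\,(1-Z).
\]
The terms of $E(Xt^{-7})E(Yt^{-8})$ with exponent divisible by $3$ add up to $1+Z+Z^2=(1-Z)^{-1}$, so $e$ is reduced. Put $x_a=\sum_{n\geq1}t^{-a/3^n}$, so that $x_a^3-x_a=t^{-a}$ and $\partial(x_a)=at^{-a}$. Since $1-Z=E(-Z)E(Z^2)$, a solution of \eqref{eq:frobenius} is
\[
f=E(Xx_7)\,E(Yx_8)\,E(-XYx_{15})\,E(X^2Y^2x_{30}).
\]
Thus $\partial(f)f^{-1}=7Xt^{-7}+8Yt^{-8}$ has a pole of order $8$. On the other hand, the extensions generated by $x_7,x_8,x_{15},x_{30}$ have breaks $7,8,5,10$. The group $G^{10}$ therefore fixes the first three factors of $f$ and moves the last one, and $b(\rho)=10$.
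\end{example}

\section{Digits of exponents}

We next introduce the operator which supplies the missing terms, together with its higher-order companions.

\begin{defn}
For $i\in\QQ$, write the expansion of $i$ in $\QQ_p$ as $\sum_n d_n(i)p^n$ with $d_n(i)\in\{0,\dots,p-1\}$. If $i\in\ZZ[p^{-1}]$, then $d_0(i)\equiv\lfloor i\rfloor \pmod p$. Put $M=\ZZ[p^{-1}]_{\geq0}$, and for $m\in M$ put
\[
\binom{i}{m}=\prod_n\binom{d_n(i)}{d_n(m)}\in\FF_p, \qquad
\delta_m\Big(\sum_i x_it^i\Big)=\sum_i\binom{i}{m}x_it^i.
\]
The operators $\delta_m$ on $H$ are $\kbar$-linear and satisfy $v(\delta_m(x))\geq v(x)$. The operator $\delta_0$ is the identity. We write $\delta$ for $\delta_1$, so that $\delta(t^i)=d_0(i)t^i$.
\end{defn}

\begin{lemma} \label{L:digit recursion}
Let $m\in M$ satisfy $1\leq m<p$, and put $d=d_0(m)-1$. Then $d+1\neq0$ in $\FF_p$, and
\[
(d+1)\,\delta_m=\delta_{m-1}\circ(\delta-d).
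\]
\end{lemma}
\begin{proof}
We have $d_0(m)=\lfloor m\rfloor\in\{1,\dots,p-1\}$, and $m-1$ has the same digits as $m$ except that its units digit is $d$. The claim thus follows from the identity $(d+1)\binom{c}{d+1}=(c-d)\binom{c}{d}$ with $c=d_0(i)$.
\end{proof}

\begin{defn} \label{D:ring}
Put $B=\bigcup_n\kbar\llbracket z^{1/p^n}\rrbracket$ and
\[
R=\varprojlim_N\,(B/z^NB)((t^{\QQ})).
\]
This is a commutative ring containing $H\llbracket z\rrbracket$. We write its elements as formal sums $x=\sum_{m\in M}x_{(m)}z^m$ with $x_{(m)}\in H$. Then
\begin{equation} \label{eq:ring}
\varphi(x)_{(pm)}=\varphi(x_{(m)}),\qquad (xy)_{(m)}=\sum_{j+l=m}x_{(j)}y_{(l)},
\end{equation}
where in the second formula each power of $t$ receives only finitely many nonzero contributions. In particular, $v((xy)_{(m)})\geq\inf_{j+l=m}\{v(x_{(j)})+v(y_{(l)})\}$. The same statements hold in $A_R$.

For $i\in\QQ$, let $(1+z)^i\in B$ be the $p^n$-th root of the binomial series $(1+z)^{p^ni}$, for any $n \geq 0$ with $p^ni\in\ZZ_p$. Then $i\mapsto(1+z)^i$ is a homomorphism $\QQ\to B^\times$, and
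\[
(1+z)^i=\prod_n(1+z^{p^n})^{d_n(i)}=\sum_{m\in M}\binom{i}{m}z^m.
\]
Consequently, the \emph{termwise substitution}
\[
\tau: H\to R,\qquad \tau\Big(\sum_ix_it^i\Big)=\sum_ix_i(1+z)^it^i=\sum_{m\in M}\delta_m(x)z^m,
\]
is a ring homomorphism.
\end{defn}

\section{Taylor expansions and ramification}

There is a second way to substitute $t(1+z)$ for $t$ in an algebraic series. Its radius of convergence measures ramification. This fact is classical (see \S\ref{sec:literature}), but we prove the precise form that we need.

\begin{defn}
The map $\tau$ carries $K$ into $K\llbracket z\rrbracket$. By Hensel's lemma, $\tau|_K$ extends uniquely to a ring homomorphism
\[
T:\Ksep\to\Ksep\llbracket z\rrbracket\subset R
\]
with $T(x)\equiv x\pmod z$. We call $T$ the \emph{Taylor substitution}. The coefficient of $z$ in $T(x)$ is $\partial(x)$.

For $h\geq0$, let $\calB_h$ be the subring of $H\llbracket z\rrbracket$ consisting of those $x$ for which $v(x_{(m)})+hm$ is bounded below. Note that $T(K)\subset\calB_0\subset\calB_h$.
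\end{defn}

\begin{lemma} \label{L:radius}
Let $L=k'((u))$ be a finite Galois extension of $K$, with ramification index $n$ and Herbrand function $\psi_{L/K}$. Let $b$ be its largest upper break, with $b=0$ if $L/K$ is tame.
\begin{enumerate}
\item[(a)]
For $h\geq0$, we have $T(L)\subset\calB_h$ if and only if $h\geq b$.
\item[(b)]
Let $\sigma$ be a continuous $k'$-linear automorphism of $L$ with $n\,v(\sigma(u)/u-1)>\psi_{L/K}(b)$, and put $z_\sigma=\sigma(t)/t-1$. Then $v(z_\sigma)>b$, and for $x\in L$ the value of $T(x)$ at $z=z_\sigma$ is $\sigma(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $t=P(u)$ with $P$ a power series over $k'$ of order $n$, and put
\[
Q(y)=\frac{P(u(1+y))}{P(u)}-1\in k'\llbracket u\rrbracket\llbracket y\rrbracket.
\]
Let $W$ be the wild inertia group of $L/K$. The reduction of $Q$ modulo $u$ is $(1+y)^n-1$, which vanishes at $y=0$ to order $\#W$. The elements $y_g=g(u)/u-1$ for $g\in W$ are distinct zeros of $Q$ of positive valuation. By Weierstrass preparation,
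\[
Q(y)=\epsilon(y)\prod_{g\in W}(y-y_g)
\]
for some unit $\epsilon$ of $k'\llbracket u\rrbracket\llbracket y\rrbracket$.

Let $r$ be the maximum of $v(y_g)$ over $g\in W\setminus\{1\}$, with $r=0$ if $W$ is trivial. Then $nr=\psi_{L/K}(b)$, and the formula for the inverse of $\psi_{L/K}$ in \cite[Chapter~IV, \S3, Lemma~3]{serre-lf} gives
\[
b=\sum_{g\in W}\min\{r,v(y_g)\}=r+v(Q'(0)).
\]
Choose $\lambda\in L$ with $v(\lambda)=r$ and put $\mu=Q'(0)\lambda$, so that $v(\mu)=b$. The series
\[
\tilde Q(Y)=\frac{Q(\lambda Y)}{\mu}=\frac{\epsilon(\lambda Y)}{\epsilon(0)}\,Y\prod_{g\neq1}\Big(1-\frac{\lambda}{y_g}Y\Big)
\]
has integral coefficients and linear term $Y$. Its compositional inverse $\tilde Q^{-1}$ therefore also has integral coefficients. Put $y(z)=\lambda\tilde Q^{-1}(z/\mu)$, so that $Q(y(z))=z$. We claim that
\begin{equation} \label{eq:taylor}
T\Big(\sum_jx_ju^j\Big)=\sum_jx_ju^j(1+y(z))^j \qquad (x_j\in k').
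\end{equation}
Indeed, the right side defines a $k'$-linear ring homomorphism $L\to L\llbracket z\rrbracket$, continuous in each coefficient, which lifts the identity and sends $t$ to $t(1+z)$. It must be $T$ by uniqueness.

The coefficient of $z^m$ in $(1+y(z))^j$ has valuation at least $-bm$ for every $j\in\ZZ$, so $T(L)\subset\calB_b$. Suppose that $b>0$. Then $r>0$, and the reduction of $\tilde Q$ is a polynomial of degree at least $2$. The compositional inverse of this polynomial is not a polynomial, so infinitely many coefficients of $\tilde Q^{-1}$ are units. Hence $T(u)\notin\calB_h$ for $h<b$. This proves (a).

In (b), we have $\sigma(u)/u-1=\lambda Y_\sigma$ with $v(Y_\sigma)>0$. Since $\sigma(t)=P(\sigma(u))$, we get $z_\sigma=\mu\tilde Q(Y_\sigma)$. Thus $v(z_\sigma)>b$ and $y(z_\sigma)=\lambda Y_\sigma$, and we conclude by \eqref{eq:taylor}.
\end{proof}

\section{Comparison of the two substitutions}

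Throughout this section, let $\rho:G\to A^\times$ be a continuous homomorphism with period $f$.

\begin{defn} \label{D:theta}
Put
\[
U=\tau(f)\,T(f)^{-1}=\sum_{m\in M}U_mz^m\in A_R.
\]
Since $\tau$ and $T$ agree on $K$, the element $U$ depends only on $\rho$ and not on $f$. Since $T(f)$ involves only integral powers of $z$, we have $U_0=1$, and $U_1$ equals
\[
\Theta=(\delta(f)-\partial(f))f^{-1}.
\]
We write $\Theta=\sum_\gamma\Theta_\gamma t^{-\gamma}$ with $\Theta_\gamma\in A_{\kbar}$. The formation of $\Theta$ commutes with homomorphisms of algebras.
\end{defn}

\begin{lemma} \label{L:invariance}
The following statements hold.
\begin{enumerate}
\item[(a)]
We have $\varphi(U)=U$. That is, $U_{pm}=\varphi(U_m)$ for all $m\in M$.
\item[(b)]
For $m<p$, we have $U_m=\delta_m(\varphi(f))\,\varphi(f)^{-1}$. In particular, $\Theta=\delta(\varphi(f))\,\varphi(f)^{-1}$.
\end{enumerate}
\end{lemma}
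\begin{proof}
Ring homomorphisms commute with $\varphi$, and $\tau(e)=T(e)$ for $e$ as in \eqref{eq:frobenius}. Hence
\[
\varphi(U)=\tau(fe)\,T(fe)^{-1}=U.
\]
This proves (a). It also shows that $U=\tau(\varphi(f))\,\varphi(T(f^{-1}))$. The second factor is a power series in $z^p$ with constant term $\varphi(f)^{-1}$, whence (b).
\end{proof}

The key point is that the single coefficient $U_1$ controls all of the others.

\begin{lemma} \label{L:one coefficient}
Put $h=\max\{0,-v(\Theta)\}$. Then $v(U_m)\geq-hm$ for all $m\in M$.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:invariance}(a), the ratio $v(U_m)/m$ is unchanged when $m>0$ is multiplied by $p$, so it takes all of its values on $1\leq m<p$. By Lemma~\ref{L:invariance}(b), it is bounded below on that range. There is thus a least real number $h^*\geq0$ such that $v(U_m)\geq-h^*m$ for all $m$. Clearly $h^*\geq h$.

Put $F=\varphi(f)$, so that $\delta(F)=\Theta F$. Let $1\leq m<p$ and put $d=d_0(m)-1$. By Lemma~\ref{L:digit recursion},
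\[
(d+1)U_m=\delta_{m-1}\big((\Theta-d)F\big)F^{-1}.
\]
The right side is the coefficient of $z^{m-1}$ in $\tau(\Theta-d)\,\tau(F)F^{-1}$. By Lemma~\ref{L:invariance}(b), $\tau(F)F^{-1}$ and $U$ have the same coefficients in degrees less than $p$. We deduce that
\[
(d+1)U_m=\sum_{j+l=m-1}\delta_j(\Theta-d)\,U_l.
\]
Each $\delta_j(\Theta-d)$ has valuation at least $-h$, so $v(U_m)\geq-h-h^*(m-1)$. Therefore
\[
-\frac{v(U_m)}{m}\leq h^*-\frac{h^*-h}{m}\leq h^*-\frac{h^*-h}{p}.
\]
The last expression is nonnegative and independent of $m$. By the minimality of $h^*$, it is at least $h^*$. Hence $h^*=h$.
\end{proof}

\section{The main theorems}

We can now determine the ramification of an arbitrary representation.

\begin{theorem} \label{T:main}
Let $A$ be an algebra, let $\rho:G\to A^\times$ be a continuous homomorphism, and define $\Theta$ as in Definition~\ref{D:theta}.
\begin{enumerate}
\item[(a)]
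We have $b(\rho)=\max\{0,-v(\Theta)\}$.
\item[(b)]
For $w>0$, the ideal $I^w(\rho)$ is the ideal defined by $\{\Theta_\gamma:\gamma\geq w\}$.
\item[(c)]
Suppose that $L/K$ is a finite Galois extension, $A=\FF_p[\Gal(L/K)]$, and $\rho$ is the natural map. Then $\Gal(L/K)^w$ consists of those $g$ for which $g-1$ lies in the ideal described in (b).
\end{enumerate}
\end{theorem}
\begin{proof}
Put $b=b(\rho)$ and $h=\max\{0,-v(\Theta)\}$. Let $L$ be the fixed field of $\ker(\rho)$. It is generated as a $K$-algebra by the entries of $f^{-1}$, and its largest upper break is $b$.

We have $T(f^{-1})=\tau(f^{-1})U$. By Lemma~\ref{L:one coefficient} and \eqref{eq:ring}, the coefficient of $z^m$ in this product has valuation at least $v(f^{-1})-hm$. Hence $T(L)\subset\calB_h$, and Lemma~\ref{L:radius}(a) gives $h\geq b$.

In the other direction, Lemma~\ref{L:radius}(a) shows that the entries of $T(f^{-1})$ lie in $\calB_b$. Since $U=\tau(f)T(f^{-1})$, there is a constant $C$ such that $v(U_m)\geq-C-bm$ for all $m$. Taking $m=p^N$ and using Lemma~\ref{L:invariance}(a), we get
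\[
p^Nv(\Theta)\geq-C-bp^N.
\]
Letting $N$ tend to infinity gives $v(\Theta)\geq-b$, and so $h\leq b$. This proves (a).

An ideal $I$ contains $I^w(\rho)$ if and only if the reduction of $\rho$ modulo $I$ has break less than $w$. By (a) applied to $A/I$, this happens if and only if $\Theta_\gamma\in I_{\kbar}$ for all $\gamma\geq w$. This proves (b). In the situation of (c), $I^w(\rho)$ is the kernel of the map from $A$ to the group algebra of $\Gal(L/K)/\Gal(L/K)^w$, and the claim follows.
\end{proof}

For $p$-extensions, the product \eqref{eq:product} allows us to eliminate the period from the statement.

\begin{defn} \label{D:generators}
Let $A=\FF_p\oplus J$ be a local algebra. Let $D_0$ and $D_a$ for $a\in\ZZ'$ be elements of $J_k$, almost all zero, and put
\begin{equation} \label{eq:normal form}
e=\Big(1+\sum_{a\in\ZZ'}D_at^{-a}\Big)(1+D_0).
\end{equation}
Define $c_n\in A_k^\times$ for $n\in\ZZ$ by $c_0=1$ and $c_{n+1}=c_n\varphi^n(1+D_0)$, and put
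\[
D_{a,n}=c_n\varphi^n(D_a)c_n^{-1} \qquad (a \in \ZZ',\ n \in \ZZ).
\]
When $D_0=0$, this is simply $\varphi^n(D_a)$. For $\gamma>0$, put
\begin{equation} \label{eq:generators}
\calF_\gamma=\sum(-1)^{s-j}\big(\lceil\gamma_j\rceil-\lceil\gamma_{j-1}\rceil\big)\,D_{a_1,n_1}D_{a_2,n_2}\cdots D_{a_s,n_s}.
\end{equation}
Here $\gamma_i=a_1p^{n_1}+\cdots+a_ip^{n_i}$, with $\gamma_0=0$. The sum runs over all $s\geq j\geq1$, all $a_1,\dots,a_s\in\ZZ'$, and all integers $n_1,\dots,n_s\leq0$ such that
\[
n_1<\cdots<n_j\geq n_{j+1}\geq\cdots\geq n_s,\qquad \gamma_s=\gamma.
\]
As in Definition~\ref{D:reduced}, only finitely many terms are nonzero.
\end{defn}

\begin{lemma} \label{L:explicit}
With notation as in Definition~\ref{D:generators}, choose $c\in1+J_{\kbar}$ with $\varphi(c)=c(1+D_0)$. Let $f_1$ be the product \eqref{eq:product} associated to the reduced element
\[
e_1=c\Big(1+\sum_{a \in \ZZ'} D_at^{-a}\Big)c^{-1}.
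\]
Then $f=f_1c$ solves \eqref{eq:frobenius}, and for the associated $\rho$ we have
\[
-c^{-1}\Theta c=\sum_{\gamma>0}\calF_\gamma t^{-\gamma}.
\]
In particular, for $w>0$, $I^w(\rho)$ is the ideal defined by $\{\calF_\gamma:\gamma\geq w\}$.
\end{lemma}
\begin{proof}
We have $\varphi(f)=f_1e_1c(1+D_0)=fe$. Since $\delta$ is $\kbar$-linear, Lemma~\ref{L:invariance}(b) gives $c^{-1}\Theta c=\delta(\Pi)\Pi^{-1}$ for $\Pi=c^{-1}\varphi(f_1)c$. Since $c_n=c^{-1}\varphi^n(c)$, the element $\Pi$ is the product over $n\leq0$, in increasing order, of the factors $1+\sum_aD_{a,n}t^{-ap^n}$. Writing $[a,n]$ for $D_{a,n}t^{-ap^n}$, we therefore have
\[
\Pi=\sum_{n_1<\cdots<n_l\leq0}[a_1,n_1]\cdots[a_l,n_l],\qquad
\Pi^{-1}=\sum_{0\geq n_1\geq\cdots\geq n_l}(-1)^l[a_1,n_1]\cdots[a_l,n_l],
\]
where the sums run also over $l\geq0$ and over the $a_i$.

Now $-\delta$ multiplies $t^{-\gamma_l}$ by $\lceil\gamma_l\rceil$. A word $[a_1,n_1]\cdots[a_s,n_s]$ thus occurs in $-\delta(\Pi)\Pi^{-1}$ with coefficient $\sum_l(-1)^{s-l}\lceil\gamma_l\rceil$, the sum being over those $l \in \{0,\dots,s\}$ for which $n_1<\cdots<n_l$ and $n_{l+1}\geq\cdots\geq n_s$. For $s \geq 1$, such an $l$ exists if and only if the $n_i$ have the shape required in \eqref{eq:generators}. In that case $j$ is unique, and the possible values of $l$ are $j-1$ and $j$. This proves the formula. The last assertion follows from Theorem~\ref{T:main}(b), because $I_{\kbar}$ is stable under conjugation by $c$ for every ideal $I$.
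\end{proof}

\begin{defn} \label{D:magnus}
Choose an $\FF_p$-basis $\Lambda$ of $k$, and a subset $\Lambda_0$ of $k$ representing a basis of $k/(\varphi-1)k$. Let $\calM$ be the \emph{Magnus algebra} over $\FF_p$ on the variables $X_{a,\beta}$ for $a\in\ZZ'$, $\beta\in\Lambda$ and $X_{0,\beta}$ for $\beta\in\Lambda_0$. That is, $\calM$ is the inverse limit of the quotients of the free associative algebra in which almost all variables, and all monomials of large degree, are zero. Let $J$ be its maximal ideal. Put
\[
D_a=\sum_{\beta\in\Lambda}X_{a,\beta}\otimes\beta,\qquad D_0=\sum_{\beta\in\Lambda_0}X_{0,\beta}\otimes\beta.
\]
These are finite sums in each finite quotient of $\calM$, so \eqref{eq:generators} defines elements $\calF_\gamma\in\calM\widehat{\otimes}k$. In each finite quotient, the possible choices of $c$ in Lemma~\ref{L:explicit} form a nonempty finite set, so we may make these choices compatibly. We obtain a continuous homomorphism $\rho:G(p)\to1+J$.
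\end{defn}

\begin{theorem} \label{T:magnus}
The map $\rho$ induces an isomorphism $\FF_p\llbracket G(p)\rrbracket\cong\calM$. For $w>0$, let $\calM^w$ be the smallest closed ideal of $\calM$ such that $\calF_\gamma\in\calM^w\widehat{\otimes}k$ for all $\gamma\geq w$. Then
\[
G(p)^w=\{g\in G(p):\rho(g)\equiv1 \bmod \calM^w\},\qquad
\FF_p\llbracket G(p)/G(p)^w\rrbracket\cong\calM/\calM^w.
\]
\end{theorem}
\begin{proof}
The group $G(p)$ is a free pro-$p$ group \cite[Chapter~II, \S2.2]{serre-gc}, so $\FF_p\llbracket G(p)\rrbracket$ is itself a Magnus algebra \cite[Chapter~7]{koch}. Modulo $J^2$, we have
\[
\rho(g)\equiv1-\sum_{a,\beta}\chi_{a,\beta}(g)X_{a,\beta},
\]
where $\chi_{a,\beta}$ is the Artin--Schreier character of $\beta t^{-a}$. The elements $\beta t^{-a}$ which occur form a basis of $K/(\varphi-1)K=H^1(G(p),\FF_p)$. The map $\FF_p\llbracket G(p)\rrbracket\to\calM$ is thus an isomorphism on the quotients of the maximal ideals by their squares. It follows that it is an isomorphism on associated graded algebras, and hence an isomorphism.

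By Lemma~\ref{L:explicit} applied to each finite quotient of $\calM$, the ideal $\calM^w$ is the closed ideal generated by $\rho(g)-1$ for $g\in G^w$. This is the kernel of $\FF_p\llbracket G(p)\rrbracket\to\FF_p\llbracket G(p)/G(p)^w\rrbracket$, and both assertions follow.
\end{proof}

\begin{remark} \label{R:coproduct}
One may also recover the group $G(p)$ itself inside $\calM$ by a recursion. Suppose for simplicity that $k=\kbar$, so that $D_0=0$, and take $c=1$. Let $J'$ be the maximal ideal of $\calM\widehat{\otimes}\calM$. Since
\[
t^{-1}k[t^{-1}]=\bigoplus_{a\in\ZZ'}kt^{-a}\oplus(\varphi-1)t^{-1}k[t^{-1}],
\]
induction on the powers of $J'$ produces a unique $q\in1+J'\widehat{\otimes}\,t^{-1}k[t^{-1}]$ for which $q^{-1}(e\otimes e)\varphi(q)$ is reduced in every finite quotient. This element equals $\Delta(e)$ for a unique continuous homomorphism $\Delta:\calM\to\calM\widehat{\otimes}\calM$. Both $\Delta(f)$ and $(f\otimes f)q$ solve the Frobenius equation for $\Delta(e)$, and both equal $1$ plus terms of negative exponent, so they coincide. Hence $\Delta(\rho(g))=\rho(g)\otimes\rho(g)$. That is, $\Delta$ is the coproduct of the completed group algebra, and $G(p)$ is the set of $x\in1+J$ with $\Delta(x)=x\otimes x$.
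\end{remark}

\section{Corollaries}
\label{sec:corollaries}

The terms of \eqref{eq:generators} with $n_j=0$ have coefficient $(-1)^{s-j}a_j$, and come from the derivation $\partial$. The other terms come from $\delta$, and record carries in base $p$. We first show that the carries can be ignored in small class. For $p=3$, Example~\ref{exa:counter} shows that the range is optimal.

\begin{cor} \label{C:small class}
Let $A=\FF_p\oplus J$ be a local algebra with $J^{p+1}=0$. Let $e\in A_K$ be reduced, let $f$ be the product \eqref{eq:product}, and put $\Omega=\partial(f)f^{-1}$. Then $b(\rho)=\max\{0,-v(\Omega)\}$. Consequently, $I^w(\rho)$ is the ideal defined by the coefficients of $t^{-\gamma}$ in $\Omega$ for $\gamma\geq w$.
\end{cor}
\begin{proof}
Since $\partial(fe)=\partial(\varphi(f))=0$, we have
\[
\Omega=-f\,\partial(e)e^{-1}f^{-1},\qquad \Theta=\delta(f)f^{-1}-\Omega.
\]
By Theorem~\ref{T:main}, it suffices to check that for each $h\geq0$, the conditions $v(\Omega)\geq-h$ and $v(\Theta)\geq-h$ are equivalent. Say that $x\in A_H$ is \emph{$h$-bounded} if for each $s\geq0$, its image modulo $J^{s+1}$ has valuation at least $-sh$. The $h$-bounded elements form a ring which is stable under $\delta$ and under inversion of elements of $1+J_H$.

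If $e$ is $h$-bounded, then $f$ and $\delta(f)f^{-1}$ are $(h/p)$-bounded. As $J^{p+1}=0$, we get $v(\delta(f)f^{-1})\geq-h$, and the two conditions are equivalent.

Otherwise, let $s\geq1$ be the least integer such that the image of $e$ modulo $J^{s+1}$ has pole order $a>sh$. Work modulo $J^{s+1}$, and write $e=e'+e''$, where $e''$ collects the terms of exponent less than $-sh$. By the choice of $s$, the element $e'$ is reduced and $h$-bounded, and the coefficients of $e''$ lie in $J^s_k$ and so are killed by $J$. Define $f'$ and $\Omega'$ using $e'$. Then
\[
\Omega=\Omega'-\partial(e''),\qquad \delta(f)f^{-1}=\delta(f')f'^{-1}+\delta\Big(\sum_{n<0}\varphi^n(e'')\Big).
\]
Here $v(\Omega')\geq-sh>-a$, and $v(\partial(e''))=-a$ because $a$ is prime to $p$. Moreover, $v(\delta(f)f^{-1})\geq-a/p$. So $\Omega$ and $\Theta$ both have valuation $-a<-h$ modulo $J^{s+1}$, and both conditions fail.

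The last assertion follows by applying the first one to the quotients of $A$.
\end{proof}

In each finite quotient, the infinite family of relations $\calF_\gamma$ is produced by a single finite piece of semilinear algebra.

\begin{cor} \label{C:automatic}
With notation as in Definition~\ref{D:generators}, the entries of $\sum_\gamma\calF_\gamma t^{-\gamma}$ are $p$-quasi-automatic in the sense of \cite[Definition~6.3]{k-algebraicity}.
\end{cor}
\begin{proof}
By \cite[Theorem~10.6]{k-algebraicity}, a series $x$ is algebraic over $\kbar((t))$ if and only if the series $\sum_{0\leq i<1}x_{n+i}t^i$ for $n\in\ZZ$ are $p$-quasi-automatic and span a finite-dimensional space. If $x$ is supported on $\ZZ[p^{-1}]$, then $\delta$ multiplies the $n$-th of these series by $n$, and so preserves algebraicity. In the notation of the proof of Lemma~\ref{L:explicit}, the entries of $\delta(\Pi)\Pi^{-1}$ are therefore algebraic. They have bounded support, so they are $p$-quasi-automatic by \cite[Corollary~9.4]{k-algebraicity}.
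\end{proof}

\begin{example}
Let $A$ be generated by the strictly upper triangular matrices of size $s+1$, with elementary matrices $E_{i,j}$. Take $e=1+\sum_{i=1}^sE_{i,i+1}t^{-a_i}$ with $a_i\in\ZZ'$. The largest $\gamma$ which can occur in \eqref{eq:generators} is $a_1+\cdots+a_s$, and there $\calF_\gamma=(-1)^{s-1}a_1E_{1,s+1}$. So the break is $a_1+\cdots+a_s$, for every $s$ and $p$.

Now take $s=2$, with $a_1<a_2$ and $a_1+a_2\in\ZZ'$, and add $\lambda E_{1,3}t^{-a_1-a_2}$ to $e$ for some $\lambda \in k$. Then $\calF_{a_1+a_2}=((a_1+a_2)\lambda-a_1)E_{1,3}$. The next $\gamma$ which can occur is $a_2+a_1/p$, where $\calF_\gamma=a_2E_{1,3}$. So for exactly one value of $\lambda$ the break drops to $a_2+a_1/p$. This is the familiar nonintegral break of a Heisenberg extension.
\end{example}

\section{An analogue in mixed characteristic}
\label{sec:mixed}

Let $F$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$, and let $G_F$ be its absolute Galois group. We use the field of norms to determine the ramification of a representation of $G_F$ from its $(\varphi,\Gamma)$-module.

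\begin{defn} \label{D:norms}
Put $F_\infty=F(\mu_{p^\infty})$ and $\Gamma=\Gal(F_\infty/F)$, and let $\psi$ be the Herbrand function of $F_\infty/F$. Take $K=k((t))$ to be the field of norms of $F_\infty/F$. We use the following results of Fontaine and Wintenberger \cite[\S3.2, \S3.3]{wintenberger}. The group $G_F$ acts on $\Ksep$, and this action identifies the absolute Galois group of $F_\infty$ with $G$. For $w>0$, the following hold.
\begin{enumerate}
\item[(i)]
The map $G_F^w\to\Gamma^w$ is surjective with kernel $G^{\psi(w)}$.
\item[(ii)]
Let $F'/F$ be a finite Galois extension, and let $L=k'((u))$ be the field of norms of $F'F_\infty/F$, with ramification index $n$ over $K$. Then each $\sigma\in G_F^w$ acts on $L$ by a continuous $k'$-linear automorphism satisfying $n\,v(\sigma(u)/u-1)\geq\psi_{L/K}(\psi(w))$.
\end{enumerate}
Statement (ii) is the compatibility of the field of norms with the lower numbering, since the Herbrand function of $F'F_\infty/F$ is $\psi_{L/K}\circ\psi$.
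\end{defn}

\begin{defn}
Let $\rho:G_F\to A^\times$ be a continuous homomorphism, let $f$ be a period of $\rho|_G$, and define $e$ and $\Theta$ as before. For $\sigma\in G_F$, put
\[
C_\sigma=f^{-1}\rho(\sigma)\sigma(f).
\]
Since $G$ is normal in $G_F$, this element lies in $A_K^\times$ and depends only on the image of $\sigma$ in $\Gamma$. The elements $e$ and $C_\sigma$ are the matrices of the $(\varphi,\Gamma)$-module of $\rho$.

Put $e_N=e\,\varphi(e)\cdots\varphi^{N-1}(e)$, so that $\varphi^N(f)=fe_N$. Since $T(\varphi^N(f))\equiv\varphi^N(f)\pmod{z^{p^N}}$, the series $S(z)=f^{-1}T(f)$ is given in terms of $e$ by the $z$-adic limit
\[
S(z)=\lim_{N\to\infty}e_N(t)\,e_N(t(1+z))^{-1}.
\]
\end{defn}

\begin{theorem} \label{T:mixed}
For $w>0$, we have $\rho(G_F^w)=1$ if and only if the following conditions hold.
\begin{enumerate}
\item[(a)]
We have $v(\Theta)>-\psi(w)$.
\item[(b)]
For each $\sigma$ in some (hence any) set of topological generators of $\Gamma^w$, we have $C_\sigma=S(\sigma(t)/t-1)$. The right side converges by virtue of (a).
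\end{enumerate}
Consequently, the ideal of $A$ generated by $\rho(G_F^w)-1$ is the smallest ideal modulo which (a) and (b) hold.
\end{theorem}
\begin{proof}
By Theorem~\ref{T:main}, condition (a) says that $\rho(G^{\psi(w)})=1$. By Definition~\ref{D:norms}(i), it is necessary, so we may assume that it holds. Take $F'$ in Definition~\ref{D:norms}(ii) to be the fixed field of $\ker(\rho)$. Then $L$ is the fixed field of $\ker(\rho|_G)$, and its largest upper break is less than $\psi(w)$. Lemma~\ref{L:radius}(b) thus applies to every $\sigma\in G_F^w$, and gives $\sigma(f)=f\,S(z_\sigma)$. Hence
\[
C_\sigma=f^{-1}\rho(\sigma)f\cdot S(z_\sigma).
\]
So $\rho(\sigma)=1$ if and only if $C_\sigma=S(z_\sigma)$. Since $\rho|_{G_F^w}$ factors through $\Gamma^w$, it is enough to test this on lifts of topological generators. The last assertion follows by passing to quotients of $A$.
\end{proof}

\section{Computational aspects}

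For a given $p$-extension, only an explicit finite part of \eqref{eq:generators} is needed. The ramification ideals can therefore be computed from the coefficients of $e$ by arithmetic in $A_k$, without constructing the extension.

\begin{prop}
With notation as in Definition~\ref{D:generators}, suppose that $\#J=p^N$, that $J^{\kappa+1}=0$, and that $D_a=0$ for $a>a_0$. Choose an integer $\ell \geq 1$ with $p^\ell>\kappa a_0$. Then for $w>0$, $I^w(\rho)$ is the ideal defined by the $\calF_\gamma$ with $\gamma\in p^{-N}\ZZ\cap[w,\kappa a_0]$. For these $\gamma$, every nonzero term of \eqref{eq:generators} has $n_i>-N-\kappa\ell$ for all $i$.
\end{prop}
\begin{proof}
Let $I$ be the ideal defined by these elements, and let $b$ be the break of $\rho$ modulo $I$. The order of the image of $\rho$ divides $p^N$, so $b\in p^{-N}\ZZ$. If $b\geq w$, then $\calF_b\notin I_{\kbar}$ by Theorem~\ref{T:main}(a) and Lemma~\ref{L:explicit}. This forces $b\leq\kappa a_0$, contradicting the definition of $I$. Hence $I\supseteq I^w(\rho)$, and the reverse inclusion holds by Lemma~\ref{L:explicit}.

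A nonzero term has $s\leq\kappa$. Suppose that some $n_i$ is at most $-N-\kappa\ell$. Then one of the $\kappa$ intervals $(n-\ell,n]$ with $n=-N,-N-\ell,\dots,-N-(\kappa-1)\ell$ contains none of $n_1,\dots,n_s$. For this $n$, the sum of those $a_ip^{n_i}$ with $n_i\leq n-\ell$ lies in $p^n\ZZ$, as $\gamma$ and the other summands do. But this sum is positive and at most $\kappa a_0p^{n-\ell}<p^n$, a contradiction.
\end{proof}

\section{Relation to the literature}
\label{sec:literature}

We close by recording what is taken from earlier work, and what we have not addressed.

\begin{itemize}
\item
The use of a universal Frobenius equation such as \eqref{eq:normal form} to present $G(p)$ is due to Abrashkin \cite{ab1, ab3}, as is the idea of indexing generators of the ramification ideals by sums $\sum a_ip^{n_i}$. In \cite{ab-forms}, he interprets his generators as the coefficients of a differential form obtained from the connection on the $\varphi$-module, under a Lie-theoretic condition on the image of Galois. Corollary~\ref{C:small class} is an associative counterpart of that statement. The operator $\delta$, and the resulting terms with $n_j<0$ in \eqref{eq:generators}, are to our knowledge new.

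\item
Elder and Keating \cite{elder-keating} determine the breaks of nonabelian extensions of degree $p^3$, and Imai \cite{imai} computes those of certain unipotent extensions from their defining equations. Theorem~\ref{T:main} applies to every finite Galois extension.

\item
Lemma~\ref{L:radius} is a form of the description of ramification by the splitting of covers over small discs, found in the work of Deligne \cite{deligne} and of Abbes and Saito \cite{abbes-saito}. Its analogue for $p$-adic differential equations is due to Christol--Mebkhout, Crew, Matsuda and Tsuzuki; see \cite{k-overview}.

\item
The expansion of Artin--Schreier roots as generalized power series goes back to Abhyankar \cite{abhyankar}. The description of all algebraic series through the digits of their exponents and semilinear products is Kedlaya's \cite{k-series1, k-algebraicity}. It is the source of our method, although his theorems are invoked only in Corollary~\ref{C:automatic}.

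\item
The strategy of \S\ref{sec:mixed}, which is to pass to the field of norms and identify the lifts of $\Gamma^w$ lying in $G_F^w$, is also Abrashkin's \cite{ab-mixed, ab-forms}. He carries it out in class less than $p$, for fields containing suitable roots of unity.

\item
Our generators are elements of the group algebra, not words in free generators of $G(p)$, and we do not claim that they form a minimal system. We have not treated imperfect residue fields.
\end{itemize}

\end{document}
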